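\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
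\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}

\title[Uniform doubling and Laplace eigenvalue estimates]{Uniform doubling and Laplace eigenvalue estimates for homogeneous Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact homogeneous Riemannian manifold of dimension $n\geq2$ satisfies $\lambda_1\diam^2\leq Cn^3(\log n)^2$, with $C$ universal. This settles a conjecture of Eldredge, Gordina and Saloff-Coste and its extension to homogeneous spaces, proposed by Lauret. We also prove their stronger conjecture that compact Lie groups are uniformly doubling. In fact, every homogeneous Riemannian manifold of polynomial volume growth is doubling with a constant that depends only on its dimension.
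\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold that is homogeneous, meaning that its isometries act transitively. Write $\lambda_1(M,g)$ for the first positive eigenvalue of its Laplacian. Li \cite{Li} showed that
\[
\lambda_1(M,g)\diam(M,g)^2\geq \pi^2/4 .
\]
Round spheres show that an upper bound for this product has to depend on the dimension. The usual comparison theorems do not provide one, because the Ricci curvature of homogeneous metrics of given dimension and diameter is not bounded below.

A Lie group is \emph{uniformly doubling} if a single constant $D$ satisfies $\vol B(x,2r)\leq D\vol B(x,r)$ for all its left-invariant metrics and all balls. Eldredge, Gordina and Saloff-Coste \cite{EGS18} posed the following two statements, of which the second implies the first.

\begin{conjecture}\label{conj}
Let $G$ be a compact connected Lie group.
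\begin{enumerate}
\item[(a)] The product $\lambda_1(G,g)\diam(G,g)^2$ is bounded over all left-invariant metrics $g$.
\item[(b)] $G$ is uniformly doubling.
\end{enumerate}
\end{conjecture}

Lauret \cite{La-hom} asked for the homogeneous version of (a).

\begin{question}\label{question}
Let $K$ be a closed subgroup of a compact connected Lie group $G$. Is $\lambda_1(G/K,g)\diam(G/K,g)^2$ bounded over all $G$-invariant metrics $g$?
\end{question}

The main theorem of \cite{La-hom} gives a positive answer when $G$ is semisimple and the isotropy representation is multiplicity free. Part (a) is known for some families of left-invariant metrics \cite{La-nat,La-grp}. Part (b) is known for tori, for $\SU(2)$ and $\SO(3)$ \cite{EGS18}, and for quotients of $\SU(2)\times\R^n$ \cite{EGS24}. More recently, Souris \cite{So} proved uniform doubling for three-parameter families of metrics on compact homogeneous spaces with cyclic brackets. Among noncompact groups, it was proved for step-two Carnot groups by Bi and Zhang \cite{BZ}, and then for all nilpotent groups by Eldredge, Gordina and Saloff-Coste \cite{EGS26}.

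Our first result answers Question~\ref{question} for every pair $(G,K)$, with a constant that is polynomial in $\dim G/K$.

\begin{theorem}\label{thm:eigen}
There is a universal constant $C$ such that every compact connected homogeneous Riemannian manifold $(M,g)$ of dimension $n\geq2$ satisfies
\[
\lambda_1(M,g)\leq \frac{C\,n^3(\log n)^2}{\diam(M,g)^2}.
\]
\end{theorem}

The second result proves Conjecture~\ref{conj}(b). Since doubling forces polynomial volume growth, its hypothesis cannot be weakened.

\begin{theorem}\label{thm:doubling}
For every $n$ there is $D(n)$ such that every connected homogeneous Riemannian $n$-manifold of polynomial volume growth satisfies
\[
\vol B(x,2r)\leq D(n)\vol B(x,r)\qquad\text{for all $x$ and all $r>0$}.
\]
In particular, this holds for all compact homogeneous manifolds, and a connected Lie group is uniformly doubling if and only if it has polynomial growth.
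\end{theorem}

For Lie groups, uniform doubling yields uniform Poincar\'e, Harnack and heat kernel estimates; see \cite{EGS18,EGS24}.

\begin{remark}
We do not determine the best constants. Flat tori show that the numerator in Theorem~\ref{thm:eigen} must be at least of order $n^2$ (Remark~\ref{rem:tori}), and the gap between the exponents $2$ and $3$ remains open. The constant $D(n)$ comes from a compactness argument and is not explicit.
\end{remark}

The two proofs are independent. For Theorem~\ref{thm:doubling} we induct on the amount of symmetry. Up to a critical scale determined by the Killing form, balls are controlled by a metric of bounded curvature, built from iterated brackets in the spirit of Nagel, Stein and Wainger \cite{NSW}. Beyond that scale, the space is controlled by a homogeneous space with a larger isotropy group. The new symmetries come from the stability of semisimple subalgebras \cite{PR} and from a torus of automorphisms like the one in the nilshadow construction (see \cite{Br}). For Theorem~\ref{thm:eigen} we use the spectral gap twice. It first produces at most $3n$ short curves whose product fills a set of measure $n^{-O(n)}$, and it then bounds the diameter by concentration of measure.

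\subsection*{Organization}
Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:comparison} contains the two comparison results behind the induction, which is carried out in Section~\ref{sec:doubling}. Section~\ref{sec:diam} bounds the diameter in terms of $\lambda_1$ for groups with trivial center. Both theorems are deduced in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\begin{remark}
Throughout, Riemannian manifolds are connected and balls are closed. Left-invariant metrics are identified with inner products on the Lie algebra. We write $\kappa$ for the negative of the Killing form, and $\kappa(X)=\kappa(X,X)$. On a compact homogeneous space, $\mu$ is the invariant probability measure and $\Delta\geq0$ is the Laplacian.
\end{remark}

\subsection{Doubling}
A metric space is \emph{$D$-doubling at scale $r$} if each ball of radius $2r$ is covered by $D$ balls of radius $r$. It is \emph{$D$-doubling} if this holds for all $r>0$. A Riemannian submersion of complete manifolds maps balls onto balls of the same radius, so these properties pass from the total space to the base.

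A left-invariant metric is \emph{$L$-bounded} if $|[X,Y]|\leq L|X||Y|$ for all $X,Y$. By Koszul's formula, its curvature is then bounded in terms of $L$ and the dimension. By the Bishop--Gromov inequality, it is doubling at all scales $r\leq R$, with a constant depending only on $L$, $R$ and the dimension.

\begin{lemma}\label{lem:coarse}
Let $G$ be a Lie group of dimension at most $N$ with an $L$-bounded metric. Let $\pi$ be a map from $G$ to a $D$-doubling metric space such that, for some $A\geq1$,
\begin{equation}\label{eq:qi}
A^{-1}\dist(x,y)-A\leq\dist(\pi x,\pi y)\leq A\dist(x,y)\qquad(x,y\in G).
\end{equation}
Then $G$ is doubling with a constant depending only on $N,L,A,D$.
\end{lemma}

\begin{proof}
Scales $r\leq2A^2$ were treated above. For $r\geq2A^2$, cover the image of a ball of radius $2r$ by $D^k$ balls of radius $r/(4A)$, where $2^k\geq8A^2$. The preimage of each has diameter at most $r/2+A^2\leq r$.
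\end{proof}

\begin{lemma}\label{lem:lift}
Let $\Omega\subset\R^d$ be the ball of center $t_0$ and radius $\delta$ for a norm $\|\cdot\|$. Let $F:\R^d\to P$ be smooth, with $dF_t$ invertible for $t\in\Omega$. Let $\gamma:[0,1]\to P$ be a smooth path starting at $F(t_0)$ such that $\|(dF_t)^{-1}\gamma'(s)\|\leq\delta$ whenever $t\in\Omega$ and $F(t)=\gamma(s)$. Then $\gamma(1)\in F(\Omega)$.
\end{lemma}

\begin{proof}
The lift of $\gamma$ starting at $t_0$ can be continued while it stays in $\Omega$. It has speed at most $\delta$, so it cannot leave $\Omega$ before time $1$.
\end{proof}

\subsection{Lie groups of type R}
A real Lie algebra, or a connected group with that Lie algebra, is \emph{of type R} if every $\ad X$ has purely imaginary spectrum. A connected Lie group has polynomial growth if and only if it is of type R \cite{Gu,Je}.

If $K\subset G$ is compact, every invariant metric on $G/K$ lifts to a left-invariant metric on $G$ for which $G\to G/K$ is a Riemannian submersion with compact fibers. Thus $G$ has polynomial growth exactly when $G/K$ does.

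\begin{lemma}\label{lem:typeR}
Let $\fg=\fs\ltimes\fr$ be a Levi decomposition of a Lie algebra of type R. Then $\fs$ is of compact type. In a suitable basis of $\fg_\C$, all the $\ad X$ are block upper triangular with skew-Hermitian diagonal blocks. The radical $\fr$ acts on the $a$-th diagonal block by a scalar $i\alpha_a$, where $\alpha_a\in\fr^*$ vanishes on $[\fg,\fr]$.

In particular, $\kappa(X)$ is the sum of the squared Hilbert--Schmidt norms of the diagonal blocks of $\ad X$.
\end{lemma}

\begin{proof}
The Killing form of $\fs$ is nondegenerate and nonpositive, hence negative definite. Take a composition series of the $\fg$-module $\fg_\C$. On each irreducible quotient, $\fr$ acts by scalars, by Lie's theorem. These scalars are imaginary, and they vanish on $[\fg,\fr]$ as one sees by taking traces. Finally, $\fs$ acts by skew-Hermitian operators for some inner product.
\end{proof}

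\subsection{Diameter and spectrum}
We use the following published results.
\begin{itemize}
\item (Cheng \cite{Ch}.) A compact $d$-manifold with nonnegative Ricci curvature satisfies $\lambda_1\diam^2\leq2d(d+4)$.
\item (Freedman, Kitaev and Lurie \cite{FKL}.) If $G$ is compact and connected with trivial center, and $H$ is a proper closed subgroup, then $G/H$ has diameter at least $1/10$ for the metric induced by $\kappa$. They prove this for the smaller operator-norm distance.
\item (Got\^o \cite{Go}.) Every element of a compact connected semisimple Lie group is a commutator.
\item (Davies--Gaffney inequality \cite{Da}.) For measurable subsets $A,A'$ of a compact manifold at distance at least $r$,
\begin{equation}\label{eq:DG}
\int_{A'}e^{-t\Delta}1_A\,d\mu\leq\sqrt{\mu(A)\mu(A')}\;e^{-r^2/4t}.
\end{equation}
\end{itemize}
If $\lambda_1\geq1$, the left side of \eqref{eq:DG} is at least $\mu(A)\mu(A')-e^{-t}\sqrt{\mu(A)\mu(A')}$. Taking $t=r/2$ gives, as in \cite{CGY},
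\begin{equation}\label{eq:conc}
\dist(A,A')\leq\log\frac{4}{\mu(A)\mu(A')}.
\end{equation}

\section{Comparison}\label{sec:comparison}

\subsection{Comparison with a bounded metric}

\begin{proposition}\label{prop:bounded}
For every $N$ there are $L,c>0$ with the following property. Let $G$ be a connected Lie group of type R with $\dim G\leq N$, and let $g$ be a left-invariant metric with $\kappa\leq g$. Then there is an $L$-bounded left-invariant metric $g_*\leq g$ such that
\[
B_{g_*}(e,c)\subset B_g(e,1).
\]
\end{proposition}

\begin{proof}
We may assume $\dim G=N$. All constants below depend only on $N$. Let $X_1,\dots,X_N$ be a $g$-orthonormal basis. Let $W_k$ be the list of all vectors $\ad X_{i_1}\cdots\ad X_{i_k}X_{i_0}$, and set
\[
Q_k(\xi)=\sum_{w\in W_k}\xi(w)^2\qquad(\xi\in\fg^*).
\]
As elements of $\fg\otimes\fg$ we have $Q_k=\Phi^kQ_0$, where $\Phi=\sum_i\ad X_i\otimes\ad X_i$. By Lemma~\ref{lem:typeR} and the inequalities $\kappa(X_i)\leq1$, the operator $\Phi$ is block triangular with diagonal blocks of norm at most $N$. So its characteristic polynomial, of degree $d=N^2$, has bounded coefficients. The Cayley--Hamilton theorem now gives
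\[
Q_d\leq C\,Q,\qquad\text{where }Q=Q_0+\dots+Q_{d-1}.
\]

Let $g_*$ be the inner product dual to $Q$. Since $Q\geq Q_0$, we have $g_*\leq g$. Moreover,
\[
\sum_iQ(\xi\circ\ad X_i)=\sum_{k=1}^dQ_k(\xi)\leq(C+1)Q(\xi).
\]
Thus each $\ad X_i$ has bounded $g_*$-operator norm. The same then holds for $\ad w$ when $w\in W:=W_0\cup\dots\cup W_{d-1}$. The unit ball of $g_*$ is $\{\sum_{w\in W}a_ww:\sum a_w^2\leq1\}$, so $g_*$ is $L$-bounded for some $L=L(N)$.

Identify $(\fg,g_*)$ with Euclidean $\R^N$. The data consisting of the bracket and $X_1,\dots,X_N$ then lie in a compact set, defined by $L$-boundedness and the equation $\sum_{w\in W}w\otimes w=\mathrm{Id}$. For any such data, consider the vectors
\[
e^{s_1\ad X_{i_1}}\cdots e^{s_k\ad X_{i_k}}X_{i_0},\qquad k<d,\quad \textstyle\sum_l|s_l|\leq 1/(4N).
\]
They span $\R^N$, because the elements of $W$ are among their derivatives at $s=0$. The largest determinant of $N$ of them is a positive continuous function of the data, and is therefore bounded below. We obtain a basis
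\[
Y_a=\Ad(h_a)X_{i(a)},\qquad \dist_g(e,h_a)\leq1/(4N),\qquad 1\leq a\leq N,
\]
whose matrix is bounded and has bounded inverse.

Let $F(t)=\exp(t_1Y_1)\cdots\exp(t_NY_N)$. Since $g_*$ is $L$-bounded, $F^{-1}\partial_aF=Y_a+O(|t|)$. Hence $dF$ has bounded inverse on a cube $|t|_\infty\leq\delta$, with $\delta=\delta(N)\leq1/(2N)$. By Lemma~\ref{lem:lift}, the image of this cube contains a ball $B_{g_*}(e,c)$. Each factor $\exp(t_aY_a)=h_a\exp(t_aX_{i(a)})h_a^{-1}$ is within $g$-distance $1/N$ of $e$, so the image lies in $B_g(e,1)$.
\end{proof}

\subsection{Comparison with a more symmetric space}

\begin{definition}
Let $\cA(m,N,q)$ be the class of homogeneous Riemannian manifolds $(G/K,g)$ such that $G$ is connected of type R, $K$ is compact, $\kappa$ is positive definite on $\fk$, and
\[
\dim K\geq m,\qquad\dim G\leq N,\qquad\dim[\fg,\fg]\leq q .
\]
\end{definition}

The next lemma is classical \cite{PR}. We include its short proof.

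\begin{lemma}\label{lem:stable}
Let $[\cdot,\cdot]_j\to[\cdot,\cdot]_\infty$ be Lie brackets on a finite-dimensional vector space $V$. Let $\fs$ be semisimple and let $\varphi:\fs\to(V,[\cdot,\cdot]_\infty)$ be a homomorphism. Then for large $j$ there are homomorphisms $\varphi_j:\fs\to(V,[\cdot,\cdot]_j)$ with $\varphi_j\to\varphi$.
\end{lemma}

\begin{proof}
For a linear map $\psi:\fs\to V$, put $E_j(\psi)(Y,Z)=[\psi Y,\psi Z]_j-\psi[Y,Z]$. Let $d_{\psi,j}$ be given by the Chevalley--Eilenberg formula on $\Lambda^\bullet\fs^*\otimes V$, with $Y$ acting by $[\psi Y,\cdot]_j$. The Jacobi identities give $d_{\psi,j}E_j(\psi)=0$.

The derivative of $E_\infty$ at $\varphi$ is $d_{\varphi,\infty}$. By Whitehead's lemma, its image is the whole space of $2$-cocycles. Let $U$ be a complement of that space in $\Lambda^2\fs^*\otimes V$. The implicit function theorem gives $\varphi_j\to\varphi$ with $E_j(\varphi_j)\in U$. The map $d_{\varphi,\infty}$ is injective on $U$, hence so is $d_{\varphi_j,j}$ for large $j$. Therefore $E_j(\varphi_j)=0$.
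\end{proof}

\begin{proposition}\label{prop:symmetry}
Let $G_j$ be simply connected Lie groups of type R with $\dim G_j\leq N$ and $\dim[\fg_j,\fg_j]\leq q$, equipped with $L$-bounded metrics $g_j$. Suppose that $\kappa\geq g_j$ on some $m$-dimensional subspace of $\fg_j$. Then, along a subsequence, there are $M_j\in\cA(m,2N,q)$ and maps $\pi_j:G_j\to M_j$ that satisfy \eqref{eq:qi} with $A$ independent of $j$.
\end{proposition}

\begin{proof}
After passing to a subsequence, identify all $(\fg_j,g_j)$ with one Euclidean space $V$ in such a way that the brackets converge. The limit $\fg_\infty=\fs\ltimes\fr$ is of type R, and its Killing form has rank at least $m$. In what follows $j$ is large, and ``bounded'' means uniformly in $j$.

\smallskip\noindent\emph{Step 1: the semisimple part.}
Let $S$ be the compact simply connected group with Lie algebra $\fs$. Lemma~\ref{lem:stable} gives injective homomorphisms $\varphi_j:\fs\to\fg_j$ converging to the inclusion. They integrate to homomorphisms $S\to G_j$ with compact images $S_j$. Every element of $S_j$ is $\exp\varphi_j(Y)$ with $Y$ in a fixed bounded subset of $\fs$. Hence $S_j$ has bounded diameter, $\Ad(S_j)$ is bounded, and the resulting representations of $S$ on $V$ converge uniformly.

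\smallskip\noindent\emph{Step 2: the torus.}
Let $\alpha_a\in\fr^*$ be the functionals of Lemma~\ref{lem:typeR} for $\fg_\infty$. Their common kernel lies in the null space of the Killing form, so they span a space of dimension at least $m-\dim\fs$. They vanish on $[\fs,\fr]$, and $\fr=\fz+[\fs,\fr]$, where $\fz$ is the centralizer of $\fs$ in $\fr$. So we can choose $X\in\fz$ for which the set $\Sigma=\{\alpha_a(X)\}$ generates a subgroup $\Lambda\subset\R$ with
\[
m-\dim\fs\leq\rank\Lambda\leq N.
\]
The spectrum of $\ad X$ is $i\Sigma$. Let $X_j$ be the average of $X$ over $\Ad(S_j)$. Then $X_j\to X$, and $X_j$ centralizes $\varphi_j(\fs)$ in $\fg_j$.

For $\sigma\in\Sigma$, let $V_{\sigma,j}\subset V_\C$ be the sum of those generalized eigenspaces of $\ad X_j$ (taken in $\fg_j$) whose eigenvalues are close to $i\sigma$. The corresponding spectral projections $P_{\sigma,j}$ converge as $j\to\infty$. Eigenvalues add under brackets and $\Sigma$ is finite, so for large $j$
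\[
[V_{\sigma,j},V_{\sigma',j}]_j\subset V_{\sigma+\sigma',j},
\]
where the right side is $0$ if $\sigma+\sigma'\notin\Sigma$. Also $P_{-\sigma,j}=\overline{P_{\sigma,j}}$. Thus the torus $T=\operatorname{Hom}(\Lambda,\mathrm U(1))$ acts faithfully on $\fg_j$ by the bounded real automorphisms
\[
\chi\longmapsto\sum_{\sigma\in\Sigma}\chi(\sigma)P_{\sigma,j}.
\]
It fixes $\varphi_j(\fs)\subset V_{0,j}$ pointwise. Its Lie algebra maps $\fg_j$ into $\bigoplus_{\sigma\neq0}V_{\sigma,j}$. The operator $\ad X_j$ is invertible on this sum, so the sum lies in $[\fg_j,\fg_j]_\C$.

\smallskip\noindent\emph{Step 3: the new space.}
As $G_j$ is simply connected, $T$ acts on it. Put
\[
\widehat G_j=G_j\rtimes T,\qquad K_j=S_j\times T,\qquad M_j=\widehat G_j/K_j=G_j/S_j.
\]
Then $\dim\widehat G_j\leq2N$ and $\dim K_j\geq m$, and the derived algebra of $\widehat\fg_j$ is $[\fg_j,\fg_j]$. The group $\widehat G_j$ is of type R because $\widehat G_j/T=G_j$ has polynomial growth.

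The algebra $\fk_j$ acts faithfully on $\fg_j$. Indeed, an element acting trivially on $\varphi_j(\fs)$ lies in the Lie algebra of $T$, and $T$ acts faithfully. Since $K_j$ is compact, $\kappa$ is therefore positive definite on $\fk_j$.

Average $g_j$ over the bounded group $\Ad(K_j)|_{\fg_j}$. The result $g_j'$ is comparable to $g_j$ within a bounded factor. It is invariant under $T$ and under right translations by $S_j$, so it descends to a $\widehat G_j$-invariant metric on $M_j$. With this metric, $M_j\in\cA(m,2N,q)$. The projection $\pi_j:(G_j,g_j')\to M_j$ is a Riemannian submersion whose fibers have bounded diameter, which gives \eqref{eq:qi}.
\end{proof}

\section{Doubling estimates}\label{sec:doubling}

\begin{theorem}\label{thm:class}
For all $m,N,q$ there is $D$ such that every member of $\cA(m,N,q)$ is $D$-doubling.
\end{theorem}

\begin{proof}
Fix $q$. We use downward induction on $m$, for all $N$ at once. If $Y\in\fk$ acts trivially on $[\fg,\fg]$, then $(\ad Y)^2=0$, so $\kappa(Y)=0$ and $Y=0$. Hence $\dim K\leq q^2$, and the class is empty for $m>q^2$.

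Assume the assertion for $\cA(m+1,2N,q)$, and let $M=(G/K,g)\in\cA(m,N,q)$. Let $\fp$ be the $\kappa$-orthogonal complement of $\fk$. It is $\Ad(K)$-invariant, and we identify it with the tangent space at the base point. Define $a\geq0$ by
\[
a^2=\max\{\kappa(X):X\in\fp,\ g(X,X)\leq1\}.
\]
For $r>0$, equip the universal cover $\widetilde G$ with the left-invariant metric
\[
g_r=\kappa|_\fk\oplus r^{-2}g|_\fp .
\]
Then $(\widetilde G,g_r)\to(M,r^{-2}g)$ is a Riemannian submersion.

\smallskip\noindent\emph{Scales with $ra\leq1$.}
Here $\kappa\leq g_r$, so Proposition~\ref{prop:bounded} provides an $L$-bounded metric $g_*\leq g_r$. The ball $B_{g_r}(e,2)\subset B_{g_*}(e,2)$ is covered by $D_0=D_0(N)$ balls $B_{g_*}(x,c)\subset B_{g_r}(x,1)$. Thus $M$ is $D_0$-doubling at scale $r$. If $a=0$, this covers all scales.

\smallskip\noindent\emph{The remaining scales.}
Let $a>0$, and rescale $g$ so that $a=1$. Let $g_*$ be the metric that Proposition~\ref{prop:bounded} associates with $g_1$. Subdividing geodesics gives, for $r\geq1$,
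\[
B_{g_1}(x,2r)\subset B_{g_*}(x,2r),\qquad B_{g_*}(x,cr/2)\subset B_{g_1}(x,r).
\]
So if $(\widetilde G,g_*)$ is $D$-doubling, then $M$ is $D^k$-doubling at all scales $r\geq1$, where $k=k(N)$. Moreover, if $X\in\fp$ attains the maximum defining $a$, then
\begin{equation}\label{eq:gain}
\kappa=g_1\geq g_*\quad\text{on }\fk\oplus\R X,\qquad\dim(\fk\oplus\R X)\geq m+1 .
\end{equation}

Now suppose that the optimal doubling constants of a sequence in $\cA(m,N,q)$ tend to infinity. By the two previous paragraphs, so do those of the associated groups $(\widetilde G,g_*)$. By \eqref{eq:gain}, Proposition~\ref{prop:symmetry} applies to these groups with $m+1$ in place of $m$. Along a subsequence it compares them with members of $\cA(m+1,2N,q)$, which are uniformly doubling by induction. Lemma~\ref{lem:coarse} then bounds the doubling constants along that subsequence, a contradiction.
\end{proof}

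\section{Diameter estimates}\label{sec:diam}

Let $M=G/K$ be a homogeneous Riemannian manifold with $G$ compact and connected, and with base point $o$. Set
\[
\ell(x)=\dist(o,xo)\qquad(x\in G).
\]
This function is subadditive, and $\ell(x^{-1})=\ell(x)$.

If $H$ is a closed normal subgroup, the orbit space $H\backslash M$ is $G/H$-homogeneous, and we give it the Riemannian submersion metric. Pulling back test functions shows that $\lambda_1(H\backslash M)\geq\lambda_1(M)$, where a point has $\lambda_1=\infty$.

\begin{lemma}\label{lem:comm}
Let $H,H',H''$ be closed normal subgroups of $G$ that centralize one another, with $H$ connected and semisimple. Then
\[
\ell\leq2\diam(H'\backslash M)+2\diam(H''\backslash M)\quad\text{on }H.
\]
\end{lemma}

\begin{proof}
By Got\^o's theorem, any element of $H$ is a commutator $[x,y]$ with $x,y\in H$. Choose $x'\in H'$ and $y'\in H''$ with $\ell(x'x)\leq\diam(H'\backslash M)$ and $\ell(y'y)\leq\diam(H''\backslash M)$. Then $[x,y]=[x'x,y'y]$.
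\end{proof}

\begin{definition}
We call $M$ an \emph{$n$-space} if $G$ has trivial center and
\[
\dim G\leq n^2,\qquad\rank K\leq n,\qquad\dim M\leq n,\qquad\lambda_1(M)\geq1 .
\]
The action of $G$ need not be effective.
\end{definition}

\begin{theorem}\label{thm:nspace}
For $n\geq2$, every $n$-space has diameter at most $Cn^{3/2}\log n$.
\end{theorem}

For the rest of this section $M$ is an $n$-space, and $C$ denotes universal constants. An $n$-space is also an $(n+1)$-space, so we may assume that $n$ exceeds a universal constant.

Write $G=\prod_jG_j$ as a product of simple groups; there are at most $n^2$ of them. The quotient of $M$ by a product of simple factors is again an $n$-space. The component of $Z\in\fg$ in $\fg_j$ is denoted by $Z_j$.

We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for $\kappa$ and its norm, so that $\|\ad Z\|\leq|Z|$ in operator norm. The metrics that $\kappa$ induces on $G$, on its factors and on their quotients are called \emph{normal}. They have nonnegative curvature, and diameter at most $2\pi n$ by Myers' theorem. By Bishop--Gromov, a normal ball of radius $\varepsilon\leq1$ in such a space of dimension $d$ satisfies
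\begin{equation}\label{eq:ball}
\mu(\text{ball})\geq(\varepsilon/2\pi n)^d .
\end{equation}

\subsection{Two consequences of the spectral gap}

\begin{lemma}\label{lem:average}
There is $\rho$ with $1\leq\rho\leq C\sqrt n\log n$ such that, for all $Z,\xi\in\fg$,
\[
\max_{\ell(x)\leq\rho}\langle\Ad(x)Z,\xi\rangle^2\geq n^{-2}\sum_j|Z_j|^2|\xi_j|^2-n^{-20}|Z|^2|\xi|^2 .
\]
\end{lemma}

\begin{proof}
Let $|Z|=|\xi|=1$ and $\phi(x)=\langle\Ad(x)Z,\xi\rangle^2\in[0,1]$. By Schur orthogonality, the mean of $\phi$ is
\[
I=\sum_j|Z_j|^2|\xi_j|^2/\dim\fg_j .
\]
Let $\bar\phi(xK)=\int_K\phi(xk)\,dk$. This function equals $\langle\pi(x)v,w\rangle$, where $\pi=\Ad\otimes\Ad$, the vector $v$ is $K$-fixed, and $|v|,|w|\leq1$. On such functions $\Delta$ acts by applying to $v$ a self-adjoint operator on the space of $K$-fixed vectors (see \cite[\S2.2]{La-hom}). This operator kills the $G$-fixed vectors, and on their orthogonal complement its eigenvalues are at least $\lambda_1(M)\geq1$. Hence $|e^{-t\Delta}\bar\phi-I|\leq e^{-t}$ pointwise.

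Take $\varepsilon=e^{-t}=n^{-21}$, and let $U$ be the normal ball of radius $\varepsilon$ about $o$. The probability density $f=e^{-t\Delta}1_U/\mu(U)$ satisfies $\int f\bar\phi\,d\mu\geq I-\varepsilon$. By \eqref{eq:DG} and \eqref{eq:ball}, its mass outside the $\rho$-neighborhood of $U$ is at most
\[
(2\pi n/\varepsilon)^{n/2}e^{-\rho^2/4t}\leq\varepsilon\qquad\text{for }\rho=C\sqrt n\log n .
\]
So some $y\in G$ has $\dist(yo,U)\leq\rho$ and $\phi(y)\geq I-2\varepsilon$. Choose $u\in G$ within normal distance $\varepsilon$ of $e$ such that $\dist(yo,uo)\leq\rho$. Then $x=u^{-1}y$ has $\ell(x)\leq\rho$ and $\phi(x)\geq I-4\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:speed}
There is a compact set $\cX\subset\fg$ such that, for all $X\in\cX$, $t\in\R$ and all $j$,
\begin{equation}\label{eq:speed}
\ell(\exp tX)\leq|t|,\qquad\omega_j:=\max_{Y\in\cX}|Y_j|\geq n^{-2}.
\end{equation}
\end{lemma}

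\begin{proof}
Let $\cX$ consist of those $X$ with $|X|\leq R$ whose image in $T_oM$ has length at most $1$, where $R$ is large. The first condition is clear. If $\fk$ projects nontrivially to $\fg_j$, then $\omega_j\geq1$ for large $R$.

Otherwise the projection $K_j$ of $K$ to $G_j$ is finite. The space $G_j/K_j$ is the quotient of $M$ by the other factors, so it has dimension at most $n$ and $\lambda_1\geq1$. For large $R$, each of its unit tangent vectors at the base point comes from $\cX$. Its metric is therefore at least $\omega_j^{-2}$ times the normal one. The theorems of Cheng and of Freedman, Kitaev and Lurie now give $1\leq200\,n(n+4)\,\omega_j^2$.
\end{proof}

\subsection{Separated speeds}
We call the numbers $\omega_j$ \emph{speeds}. They can differ by arbitrarily large ratios. We first treat the case in which they form well separated groups. Put $\theta=n^{11}$ and $b=\theta^2$.

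\begin{proposition}\label{prop:separated}
Let $\cX\subset\fg$ be a compact set satisfying \eqref{eq:speed}. Suppose that $G=H_1\times\dots\times H_m$, where each $H_i$ is a nontrivial product of simple factors, and that there are numbers $\beta_i>0$ with
\[
\beta_{i+1}\geq b^3\beta_i,\qquad\beta_i\leq\omega_j\leq b^2\beta_i\quad\text{whenever }G_j\subset H_i.
\]
Then $\diam M\leq Cn^{3/2}\log n$.
\end{proposition}

\begin{proof}
Write $Z^{(i)}$ for the component of $Z$ in $\fh_i$. We use the $\Ad$-invariant norm
\[
\|Z\|^2=\sum_j|Z_j|^2/\omega_j^2,
\]
whose inner product we denote by $(\cdot,\cdot)$. Let $P_i=H_i/(K\cap H_i)$, with the metric induced by $\|\cdot\|$. Put $d_i=\dim P_i$, $P=\prod_iP_i$ and $d=\dim P$. The natural map $P\to M$ is equivariant, so it pushes $\mu$ forward to $\mu$.

\smallskip\noindent\emph{Step 1: $d\leq3n$.}
Let $\fl_i$ be the projection of $\fk$ to $\fh_i$, and let $\fk_i=\fk\cap\fh_i$, which is an ideal of $\fl_i$. The Lie algebra $\fq=\fk/\bigoplus_i\fk_i$ is of compact type and embeds in $\bigoplus_i\fl_i/\fk_i$. It maps onto each summand and meets each summand trivially. So every simple ideal of $\fq$ maps injectively to at least two summands, and the center of $\fq$ injects into the sum of their centers. Consequently
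\[
\dim[\fq,\fq]\leq\dim\Big(\bigoplus_i\fl_i/\fk_i\Big)-\dim\fq=\dim\Big(\bigoplus_i\fl_i\Big)-\dim\fk\leq n .
\]
The center of $\fq$ has dimension at most $\rank K\leq n$. Thus $d=\dim M+\dim\fq\leq3n$.

\smallskip\noindent\emph{Step 2: commutator curves.}
A \emph{pair of level $i$} is a pair $(Y,h)$ of the form
\[
Y=\Ad(x)X,\qquad h=y\exp(sX')y^{-1},
\]
where $X,X'\in\cX$, $\ell(x)\leq2\rho$, $\ell(y)\leq\rho$ and $0\leq s\leq\min\{1,1/\beta_i\}$. To it we attach
\[
c(t)=\exp(tY)\,h\exp(-tY)\,h^{-1},\qquad W=Y-\Ad(h)Y .
\]
Then $c(0)=e$, and direct computation gives
\begin{equation}\label{eq:curve}
c^{-1}c'=\Ad\big(h\exp(tY)h^{-1}\big)W,\qquad\ell(c(t))\leq16\rho\quad\text{for }|t|\leq1 .
\end{equation}
We have $|W_j|\leq\omega_j\min\{2,\omega_j/\beta_i\}$. If $G_j\subset H_l$ with $l<i$, then $\omega_j/\beta_i\leq b^{2-3(i-l)}\leq b^{-(i-l)}$. Therefore
\begin{equation}\label{eq:decay}
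\|W\|\leq2n,\qquad\|W^{(l)}\|\leq n\,\theta^{-2(i-l)}\quad\text{for }l<i .
\end{equation}

We claim that for every $\xi\in\fh_i$ with $\|\xi\|=1$, some pair of level $i$ has $|(W,\xi)|\geq n^{-8}$.

Choose $j$ with $\|\xi_j\|\geq1/n$, and choose $X\in\cX$ with $|X_j|=\omega_j$. Let $h=\exp(sX)$ with $s=\min\{1,1/\omega_j\}$. Then $n^{-2}\leq|sX_j|\leq1$, so $n^{-3}\leq\|\ad(sX_j)\|\leq1$. Hence there is $\eta\in\fg_j$ with $|\eta|=1$ such that $\eta'=\eta-\Ad(h^{-1})\eta$ has $|\eta'|\geq n^{-3}/2$. Lemma~\ref{lem:average}, applied to $X_j$ and $\eta'$, gives $x$ with $\ell(x)\leq\rho$ for which the pair $(\Ad(x)X,h)$ satisfies
\[
|W_j|\geq|\langle\Ad(x)X_j,\eta'\rangle|\geq\frac{\omega_j|\eta'|}{2n}\geq n^{-5}\omega_j .
\]
Now apply Lemma~\ref{lem:average} to the vectors $\sum_kW_k/\omega_k$ and $\sum_k\xi_k/\omega_k$. It gives $y$ with $\ell(y)\leq\rho$ and
\[
(\Ad(y)W,\xi)^2\geq n^{-14}-4n^{-18}\geq n^{-16}.
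\]
Conjugating the pair by $y$ proves the claim.

Let $\cW_i\subset T_oP_i$ be the compact set of images of the vectors $W^{(i)}$, over all pairs of level $i$. By the claim, the convex hull of $\pm\cW_i$ contains the ball of radius $n^{-8}$. Choose $d_i$ pairs whose images in $\cW_i$ have the largest determinant in absolute value. By Cramer's rule, every element of $\cW_i$ has coordinates in $[-1,1]$ with respect to these images. So the linear map $D_i:\R^{d_i}\to T_oP_i$ that they define satisfies
\begin{equation}\label{eq:diag}
\|D_i\tau\|\geq n^{-8}|\tau|_\infty .
\end{equation}

\smallskip\noindent\emph{Step 3: the product map.}
List the $d$ chosen pairs $(Y_a,h_a)$ in order of nondecreasing level, with curves $c_a$ and vectors $W_a$. Define $F:\R^d\to P$ by
\[
F(t)=c_1(t_1)\cdots c_d(t_d)\,o .
\]
Write $t=(t^1,\dots,t^m)$ with $t^i\in\R^{d_i}$. We restrict $t$ to the box
\[
|t^i|_\infty\leq T_i:=\frac{n^{-12}}{b^2\beta_i}.
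\]
The $T_i$ decrease with $i$. If $G_j\subset H_i$, then $T_i\omega_j\leq n^{-12}$; in particular $T_i\leq1$.

Translate $\partial_aF$ back to $o$ by the inverse of $c_1(t_1)\cdots c_d(t_d)$. By \eqref{eq:curve}, the result is the image in $T_oP$ of $\Ad(u_a)W_a$, where
\[
u_a=\big(c_{a+1}(t_{a+1})\cdots c_d(t_d)\big)^{-1}h_a\exp(t_aY_a)h_a^{-1}.
\]
If $a$ has level $i$, then only parameters of level at least $i$ occur in $u_a$. For each $G_j\subset H_i$, the $G_j$-component of $u_a$ is thus within normal distance $2d\,n^{-12}\leq6n^{-11}$ of $e$. By \eqref{eq:decay},
\begin{equation}\label{eq:error}
\|\Ad(u_a)W_a^{(i)}-W_a^{(i)}\|\leq12n^{-10}.
\end{equation}
For $l\neq i$ we use only that $\Ad(u_a)$ preserves $\|W_a^{(l)}\|$.

On $\R^d$ and on the tangent spaces of $P$, introduce the weighted norms
\[
\|\tau\|_\theta=\max_l\theta^{-l}|\tau^l|_\infty,\qquad\|v\|_\theta=\max_l\theta^{-l}\|v^{(l)}\| .
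\]
After translation to $o$ we have $dF_t=\bigoplus_iD_i+E_t$. By \eqref{eq:error}, a parameter of level $i$ contributes at most $12n^{-10}\|\tau\|_\theta$ to the $i$-th weighted component of $E_t\tau$. By \eqref{eq:decay}, it contributes at most $2n\theta^{-|i-l|}\|\tau\|_\theta\leq2n^{-10}\|\tau\|_\theta$ to the $l$-th one when $l\neq i$. There are at most $3n$ parameters, so $\|E_t\tau\|_\theta\leq36n^{-9}\|\tau\|_\theta$. With \eqref{eq:diag}, this gives
\begin{equation}\label{eq:inverse}
\|dF_t\,\tau\|_\theta\geq\tfrac12n^{-8}\|\tau\|_\theta
\end{equation}
throughout the box.

Let $F_i(t^1,\dots,t^i)$ be the projection of $F(t^1,\dots,t^i,0,\dots,0)$ to $P_1\times\dots\times P_i$. The same argument proves \eqref{eq:inverse} for each $F_i$.

\smallskip\noindent\emph{Step 4: the measure of the image.}
Let
\[
\Omega_i=\big\{(t^1,\dots,t^i):|t^l|_\infty\leq(1-2^{l-i-1})T_l\text{ for all }l\leq i\big\},
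\]
with $\Omega_0$ and its image $F_0(\Omega_0)$ a point. Fix $t\in\Omega_{i-1}$. The $\|\cdot\|_\theta$-ball of radius $\theta^{-i}T_i/2$ about $(t,0)$ lies in $\Omega_i$, because $\theta^{l-i}T_i/2\leq2^{l-i-1}T_l$ for $l\leq i$.

Apply Lemma~\ref{lem:lift} and \eqref{eq:inverse} to geodesics in the fiber $\{F_{i-1}(t)\}\times P_i$ that start at $F_i(t,0)$. It follows that $F_i(\Omega_i)$ contains a ball of radius $n^{-8}T_i/4$ in this fiber. Since $\|Z\|\leq|Z|/\beta_i$ on $\fh_i$, that ball contains a normal ball of radius
\[
\beta_in^{-8}T_i/4=n^{-64}/4 .
\]
By \eqref{eq:ball} and Fubini's theorem,
\[
\mu(F_i(\Omega_i))\geq n^{-66d_i}\mu(F_{i-1}(\Omega_{i-1})).
\]
Hence $\mu(F(\Omega_m))\geq n^{-198n}$.

By \eqref{eq:curve}, the image of $F(\Omega_m)$ in $M$ lies in $B(o,48n\rho)$. So every ball of radius $48n\rho$ in $M$ has measure at least $n^{-198n}$. Applying \eqref{eq:conc} to two such balls yields
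\[
\diam M\leq96n\rho+\log4+396\,n\log n\leq Cn^{3/2}\log n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nspace}]
Take $\cX$ from Lemma~\ref{lem:speed}. For $k=0,1,2$, let $G^k$ be the product of those $G_j$ with $\lfloor\log_b\omega_j\rfloor\equiv k\pmod3$. The quotient $G^k\backslash M$ is an $n$-space for $G/G^k$, and the image of $\cX$ satisfies \eqref{eq:speed} with the same speeds. These speeds lie in the intervals $[b^{3p+k+1},b^{3p+k+3})$ with $p\in\mathbb Z$. Grouping the factors by interval, Proposition~\ref{prop:separated} gives $\diam(G^k\backslash M)\leq Cn^{3/2}\log n$ for each $k$.

Lemma~\ref{lem:comm}, applied to the three subgroups $G^k$, now gives $\ell\leq Cn^{3/2}\log n$ on each of them. The same bound follows on $G=G^0G^1G^2$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
Rescale so that $\lambda_1(M)=1$. Write $M=G/K$, where $G$ is the identity component of the isometry group. Then $K$ embeds in $\mathrm O(n)$, so $\rank K\leq n$ and $\dim G\leq n^2$.

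Let $Z$ be the center of $G$ and let $G'=[G,G]$. The quotient $Z\backslash M$ is an $n$-space for $G/Z$. Lemma~\ref{lem:comm} with $H=G'$ and $H'=H''=Z$, together with Theorem~\ref{thm:nspace}, gives $\ell\leq Cn^{3/2}\log n$ on $G'$.

The quotient $G'\backslash M$ is a point or a flat torus of dimension at most $n$ with $\lambda_1\geq1$. By Cheng's inequality, its diameter is at most $\sqrt{2n(n+4)}$. Therefore
\[
\diam M\leq\diam(G'\backslash M)+\max_{G'}\ell\leq Cn^{3/2}\log n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
The identity component $G$ of the isometry group of $M$ acts transitively with compact stabilizers, and $\dim G\leq N=n(n+1)/2$. Give $G$ a left-invariant metric for which $G\to M$ is a Riemannian submersion. Since $M$ has polynomial growth, $G$ is of type R. With trivial isotropy, $G$ therefore belongs to $\cA(0,N,N)$.

By Theorem~\ref{thm:class}, $G$ is $D(n)$-doubling, and hence so is $M$. All balls of a given radius in $M$ have the same volume, so the volume inequality follows.
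\end{proof}

\begin{remark}
Theorem~\ref{thm:doubling} also controls the higher eigenvalues of a compact homogeneous $n$-manifold. Let $r=\diam(M)/2k$, and take points $p_0,\dots,p_k$ spaced $2r$ apart on a geodesic that realizes the diameter. The functions $(r-\dist(p_i,\cdot))_+$ are nonzero on disjoint sets, and their Rayleigh quotients are at most $4D(n)/r^2$. Hence
\[
\lambda_k(M)\diam(M)^2\leq16D(n)k^2 .
\]
\end{remark}

\begin{remark}\label{rem:tori}
By the Minkowski--Hlawka theorem, there is a lattice $\Gamma\subset\R^n$ of covolume $1$ whose dual lattice has no nonzero vector shorter than $c\sqrt n$, with $c>0$ universal. The torus $\R^n/\Gamma$ then has $\lambda_1\geq4\pi^2c^2n$. It has volume $1$, so its diameter is at least a constant times $\sqrt n$. Thus the best constant in Theorem~\ref{thm:eigen} lies between multiples of $n^2$ and $n^3(\log n)^2$. We do not know whether $n^2$ is the true order.
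\end{remark}

\end{document}
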